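# Uniform BV bounds and the hydrodynamic limit for dissipative hyperbolic systems in one dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider one-dimensional conservation laws with relaxation, physical viscosity, or both, under the entropy and Shizuta–Kawashima conditions, with a strictly hyperbolic equilibrium system. For data of small total variation that are smooth and near equilibrium on the dissipative scale, we prove BV and $L^1$-stability estimates that are uniform in time and in the dissipation parameter. If each characteristic field is genuinely nonlinear or linearly degenerate, the solutions converge for all time to the entropy solution of the equilibrium system. In particular, every small BV entropy solution of the full Euler equations for an ideal gas is a limit of Navier–Stokes–Fourier solutions. The uniform estimates also hold for every strictly stable viscosity matrix, with no entropy or commutation assumption.

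## 1. Introduction

### 1.1 Setting and results

Consider
$$U_t+F(U)_x=\varepsilon\,(B(U)U_x)_x+\varepsilon^{-1}G(U),\qquad U(0)=U_0,\qquad x\in\mathbb R,\tag{1.1}$$
with $F,B,G$ smooth near $0\in\mathbb R^N$. Let $\pi$ and $\pi^\perp$ select the first $n$ and the last $N-n$ coordinates. Assume that $\pi G=0$, that $G(0)=0$, and that the derivative of $\pi^\perp G$ in the last $N-n$ variables is invertible at $0$. We allow $B=0$, and we allow $n=N$, $G=0$.

The zeros of $G$ form a graph $U=M(u)$, where $u=\pi U$. The formal limit of (1.1) is
$$u_t+f(u)_x=0,\qquad f=\pi F\circ M.\tag{1.2}$$
We assume that $f'(0)$ has real distinct eigenvalues $\lambda_1,\dots,\lambda_n$, and that one of the following holds.

**(E)** There is a smooth entropy $H$ with $H''>0$. With $S=(H'')^{-1}$:

- $F'S$ is symmetric;
- $BS$ is symmetric and nonnegative, and its kernel is independent of $U$;
- $\nabla H\cdot G\le-c|G|^2$;
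- no eigenvector of $F'(0)$ lies in $\ker B(0)\cap\ker G'(0)$ (the Shizuta–Kawashima condition).

**(P)** $n=N$, and all eigenvalues of $i\xi F'(0)+\xi^2B(0)$ have real part at least $c\xi^2$ for $\xi\in\mathbb R$.

Class (E) is the usual class of partially dissipative systems [19, 20, 24, 26]. It contains the Broadwell model and the compressible Navier–Stokes–Fourier equations. Condition (P) is the strict stability condition of Majda and Pego [22].

Put
$$\|g\|_{k,\varepsilon}=\sum_{i\le k}\varepsilon^i\|\partial_x^ig\|_{L^1},\qquad \mathcal N_\varepsilon(U_0)=\|U_0\|_{L^\infty}+\|U_0'\|_{7,\varepsilon}+\varepsilon^{-1}\|G(U_0)\|_{L^1}.$$
If $u_0^\varepsilon$ is a mollification of $u_0$ at scale $\varepsilon$, then $\mathcal N_\varepsilon(M(u_0^\varepsilon))\le C(\|u_0\|_\infty+\mathrm{TV}\,u_0)$. Thus every small BV datum for (1.2) is covered below.

**Theorem 1.** *There are $\delta_*,C>0$, independent of $\varepsilon$, with the following property. If $\mathcal N_\varepsilon(U_0)\le\delta_*$, then (1.1) has a unique global classical solution satisfying, for all $t\ge0$,*
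$$\|U(t)\|_{L^\infty}+\|U_x(t)\|_{5,\varepsilon}+\|U_t(t)\|_{5,\varepsilon}+\varepsilon^{-1}\|G(U(t))\|_{L^1}\le C\mathcal N_\varepsilon(U_0).\tag{1.3}$$
*Any two such solutions satisfy*
$$\|U(t)-\tilde U(t)\|_{L^1}\le C\|U_0-\tilde U_0\|_{6,\varepsilon}.\tag{1.4}$$

**Theorem 2.** *Suppose that $\mathcal N_\varepsilon(U_0^\varepsilon)\le\delta_*$ and $\pi U_0^\varepsilon\to u_0$ in $L^1_{\rm loc}$ as $\varepsilon\to0$. Then a subsequence of $U^\varepsilon$ converges to $M(u)$ in $L^1_{\rm loc}(\mathbb R)$, locally uniformly in $t\ge0$. Here $u$ is a BV weak solution of (1.2) with datum $u_0$. Under (E), $u$ is an entropy solution. If in addition each field of (1.2) is genuinely nonlinear or linearly degenerate, the whole family converges and $u$ is the standard semigroup (Glimm) solution.*

**Corollary 3.** *Assume (E), $\varepsilon=1$, $\mathcal N_1(U_0)\le\delta_*$ and $U_0\in L^1$. Then*
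$$\|U(t)\|_{H^1}\le C(1+t)^{-1/4}\|U_0\|_{W^{6,1}}.$$
*The $L^1$ and $L^2$ norms of $U_0$ may be arbitrarily large.*

### 1.2 Previous results

For relaxation systems with fixed $\varepsilon$, small smooth solutions exist globally and decay [15, 26, 4]. Xu and Kawashima [25], the starting point of this paper, obtain the rate $t^{-1/4}$ for data small in $B^{3/2}_{2,1}\cap L^1$. See [11, 27] for refinements. These solutions tend to a constant state and carry no persistent shock layers. Dafermos [12] constructs global BV solutions at fixed $\varepsilon$ under additional integrability assumptions.

Without special structure on the limit system, uniform BV bounds were known for the following forms of (1.1):

- $B=I$, by Bianchini and Bressan [3];
- the Jin–Xin relaxation model, by Bianchini [2];
- invertible $B(U)$ commuting with $F'(U)$, by Haspot and Jana [16].

Bressan [5, §3] lists the case of a general, possibly degenerate, viscosity matrix as an open problem.

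Convergence without BV bounds is known in particular cases. Compensated compactness treats $2\times2$ relaxation systems [9] and isentropic Navier–Stokes [10]. Chen, Kang and Vasseur [8] obtain small BV solutions of barotropic Euler from Navier–Stokes by relative entropy. As recalled in [23], uniform BV estimates were not available even there. For the full Euler system, results concerned special wave patterns, such as Riemann solutions [17] and entropy waves [13].

To my knowledge, Theorem 1 is new for Navier–Stokes (barotropic or heat-conducting), for general relaxation systems, and for general non-commuting viscosities. Theorem 2 is new for Navier–Stokes–Fourier and for general relaxation systems. We do not treat large data or multiple eigenvalues of $f'$.

### 1.3 Method

Everything follows from an $L^1$ bound for the linearized equation, proved in three steps.

1. We diagonalize the linearized flux exactly, using a nonlocal operator. Translation invariance makes all resulting errors antisymmetric bilinear expressions (§3).
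2. The scalar equations obtained are nonlocal and have no maximum principle. We convert them into renewal equations with positive kernels (§4 and §6).
3. For positive kernels, a coupling argument shows that the antisymmetric expressions are integrable over all time (§5).

The estimates in step 3 are versions of Glimm's interaction estimate [14] and of the transversal and area estimates in [3]. The use of $U_x$ together with $U_t$, and the homotopy argument for stability, also follow [3]. Diagonalization by a Riccati equation comes from the theory of exponential dichotomies. Doeblin's coupling and Doob's transform are classical tools for Markov chains.

**Notation.** Write $z=(t,x)$, $|z|=|t|+|x|$ and $\Omega=[0,T]\times\mathbb R$. Functions on $\Omega$ are extended by zero, and
$$\|g\|_*=\sup_s\|g\|_{L^1([s,s+1]\times\mathbb R)}.$$
A function is *causal* if it vanishes for $t<0$. A kernel $K(z,z')$ is causal if it vanishes for $t<t'$. Kernels are identified with integral operators. For a small $\kappa>0$, fixed in §4, put
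$$(g\wedge\tilde g)(z,z')=g(z)\otimes\tilde g(z')-\tilde g(z)\otimes g(z'),\qquad \mathcal I(g,\tilde g)=\iint e^{-\kappa|z-z'|}|g\wedge\tilde g|\,dz\,dz'.$$
Constants never depend on $T$ or on the small parameter $\delta$, which is chosen last.

## 2. A damped energy estimate

By scaling, take $\varepsilon=1$. Until §7, $U$ is a smooth solution on $\Omega$ with $U_0\in C_c^\infty$ and
$$\sup_{t\le T}\big(\|U\|_{L^\infty}+\|U_x\|_{H^6}\big)\le\delta,\qquad \mathcal N_1(U_0)\le\delta^2.\tag{2.1}$$
The linearized operator is
$$\mathcal Lh=h_t+(\mathcal Fh)_x-G'(U)h,\qquad \mathcal Fh=F'(U)h-B(U)h_x-(B'(U)h)U_x.$$
It annihilates $U_t$ and $U_x$. A bar denotes the corresponding object for $U\equiv0$.

**Proposition 4.** *If $\delta$ is small, every solution of $\mathcal Lh=0$ with $h(0)=h_0\in C_c^\infty$ satisfies*
$$\sup_{t\le T}\|h(t)\|_{W^{5,1}}\le C\|h_0\|_{W^{6,1}}.$$

The proof occupies §§2–6. Let $\iota=M'(0)$, so that $\pi\iota=I$. Let $J$ be convolution in $x$ with the Gaussian of symbol $\hat J=e^{-\xi^2/\gamma}$. Set $\mathcal L_\gamma=\mathcal L+\gamma\iota J\pi$, and let $\mathcal E(t,t')$ be its propagator.

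**Lemma 5.** *There are $c_0,C>0$, independent of small $\gamma$, such that the following holds with $\eta_0=c_0\gamma$ and $\delta\ll\gamma$. Let $\mathcal L_\gamma h=0$, $1\le k\le5$, $|\alpha|\le\eta_0$, and*
$$\tilde h=e^{\alpha\langle x-x_0\rangle+\eta_0(t-t')}h.$$
*Then*
$$\|\tilde h(t)\|_{H^k}^2+\int_{t'}^t\big(\|\tilde h_x\|_2^2+\|(I-\iota\pi)\tilde h\|_2^2+\gamma\|\tilde h\|_2^2\big)\le C\|\tilde h(t')\|_{H^k}^2.\tag{2.2}$$
*Moreover,*
$$\|U_x(t)\|_{H^6}\le C_\gamma\Big(\|U_0'\|_{H^6}+\sup_{s\le t}\|U_x(s)\|_1\Big),\tag{2.3}$$
*and every nonzero mode $e^{\tau t+i\xi x}h_*$ annihilated by $\bar{\mathcal L}$ satisfies*
$$\operatorname{Re}\tau\le-c\,\xi^2/(1+\xi^2).\tag{2.4}$$

*Proof.* Assume (E). We use Kawashima's energy method. Put $W=\nabla H$, $S_0=S(0)$ and $L=-G'(0)S_0$. Let $\Pi$ be the orthogonal projection onto the range of $BS$.

The function $W\cdot G$ is maximal at equilibria, so $\pi^\perp W(M(u))=0$. It follows that
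$$\ker L=\ker\pi^\perp,\qquad g\cdot Lg\ge c|\pi^\perp g|^2,\qquad \operatorname{ran}\iota=S_0\ker\pi^\perp.$$
Thus $\iota\pi$ is an orthogonal projection for the inner product defined by $S_0^{-1}$.

The function $g=S^{-1}e^{\alpha\langle x-x_0\rangle}h$ solves
$$Sg_t+F'Sg_x-(BSg_x)_x+Lg+\gamma J\iota\pi S_0g=\mathcal C_0g+\Pi(\mathcal C_1g)_x,$$
where $\mathcal C_0,\mathcal C_1$ have norm $O(\delta+|\alpha|)$ on $H^k$. Here we used that conjugation by the weight changes $J$ by $O(|\alpha|\gamma^{-1/2})$.

Put $\mathcal D=\|\Pi g_x\|_{H^k}^2+\|\pi^\perp g\|_{H^k}^2$. The equation gives $\|g_t\|_{H^{k-1}}\le C(\|g\|_{H^k}+\mathcal D^{1/2})$. Differentiation and integration by parts therefore yield
$$\frac d{dt}\sum_{i\le k}\langle S\partial_x^ig,\partial_x^ig\rangle+c\mathcal D+c\gamma\|J^{1/2}\pi S_0g\|_2^2\le C(\delta+|\alpha|)\|g\|_{H^k}^2.$$

By [24, Theorem 1.1], the last condition in (E) provides a matrix $K_0$ such that $K_0S_0$ is skew-symmetric and $K_0F'(0)S_0$ is positive definite on $\ker\Pi\cap\ker\pi^\perp$. Hence
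$$\frac d{dt}\langle K_0S_0g,g_x\rangle_{H^{k-1}}+c\|g_x\|_{H^{k-1}}^2\le C\mathcal D+C(\delta+|\alpha|+\gamma^2)\|g\|_{H^k}^2.$$
Add a small fixed multiple of this inequality to the previous one. We have $|g|\le C(|\pi^\perp g|+|\pi S_0g|)$ and $\xi^2+\gamma\hat J\ge\gamma$. So the total dissipation controls $c\gamma\|g\|_{H^k}^2$ and absorbs the errors. This proves (2.2). The same calculation for one Fourier mode, with $U=0$ and without damping or weight, proves (2.4).

For (2.3), take $k=6$, $\alpha=0$ and $h=U_x$. The source $\mathcal L_\gamma h=\gamma\iota J\pi h$ has $H^6$ norm at most $C\|h\|_1$. The only term needing more regularity than (2.1) is $S_tg$. By (1.1),
$$\|S_tg\|_{H^6}\le C(\delta+\|\Pi g_x\|_{H^6})\|g\|_{H^6}.$$
This is absorbed because now $\|g\|_{H^6}\le C\delta$.

Under (P), put $m=i\xi F'(0)+\xi^2B(0)$. For $t\ge0$,
$$|e^{-tm}|\le Ce^{-c\xi^2t},\qquad |e^{tm}|\le Ce^{C\xi^2t}.$$
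This follows by diagonalization for small $\xi$, and otherwise by relative compactness of the matrices $m/\xi^2$. Therefore
$$\Sigma(\xi)=\xi^2\int_0^\infty e^{-tm^*}e^{-tm}dt$$
is bounded above and below, and $\Sigma m+m^*\Sigma=\xi^2I$. Use the energy $\langle\Sigma g,g\rangle_{H^k}$ with $g=e^{\alpha\langle x-x_0\rangle}h$. Its dissipation controls $\|g_x\|_{H^k}^2+\gamma\|g\|_2^2$. The perturbation terms have $H^{k-1}$ norm $O(\delta+|\alpha|)\|g\|_{H^{k+1}}$ and are absorbed. ∎

## 3. Reduction to scalar equations

### 3.1 Reconstruction from the conserved components

Let $\mathcal S=\gamma\mathcal L_\gamma^{-1}\iota J$, with zero initial data. Its kernel is $\gamma[\mathcal E(t,t')\iota J(\cdot-x')](x)$. By (2.2), this kernel and its first four $x$-derivatives are $O(e^{-\eta_0|z-z'|})$, and
$$\|\mathcal Sg(t)\|_{W^{5,1}}\le C\int_0^te^{-\eta_0(t-s)}\|g(s)\|_1\,ds.\tag{3.1}$$

If $\mathcal Lh=0$, then $h=r+\mathcal S\pi h$, where $r=\mathcal E(t,0)h_0$. In particular $h\in L^1(\Omega)$. Put $y=\pi(h-r)$ and $r_1=\mathcal S\pi r$. Then
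$$y(0)=0,\qquad h=\mathcal Sy+r+r_1,\qquad (I-\pi\mathcal S)y=\pi r_1.\tag{3.2}$$
Decompose $h_0$ by a partition of unity of unit scale and apply (2.2) to each piece. Together with (3.1), this gives
$$\|r(t)\|_{W^{5,1}}+\|r_1(t)\|_{W^{5,1}}\le Ce^{-\eta_0t/2}\|h_0\|_{W^{6,1}}.\tag{3.3}$$
For $a\in\{t,x\}$, let $y^a$ be the function $y$ associated with $h=\partial_aU$. Note that $\|y^a\|_\infty\le C\delta$.

Use an eigenbasis in $\mathbb R^n$, so that $\Lambda=f'(0)=\operatorname{diag}(\lambda_j)$. Define
$$K=\big(\pi\mathcal F-(\Lambda-\partial_x)\pi\big)\mathcal S,\qquad \mathbf A=\Lambda-\partial_x+K.$$
Applying $\pi$ to $\mathcal L_\gamma\mathcal S=\gamma\iota J$ gives
$$\partial_t\pi\mathcal S+\partial_x\pi\mathcal F\mathcal S=\gamma J(I-\pi\mathcal S).\tag{3.4}$$
Consequently
$$\partial_t+\partial_x\mathbf A=(\partial_t+\Lambda\partial_x-\partial_x^2+\gamma J)(I-\pi\mathcal S).\tag{3.5}$$

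### 3.2 Exact diagonalization

Set $\eta=\eta_0/8$. Let $\mathcal W$ be the Banach algebra of causal kernels on $\Omega$ with norm
$$\|X\|_{\mathcal W}=\Big\|e^{\eta|\zeta|}\sup_z|X(z,z-\zeta)|\Big\|_{L^1_\zeta\cap L^\infty_\zeta}.$$
Write $\nabla_aX=(\partial_a+\partial_{a'})X$. On functions vanishing at $t=0$, this is the kernel of $[\partial_a,X]$.

Call $X$ *regular* if $\|X-\bar X\|_{\mathcal W}\le C\delta$ and
$$\nabla_aX=X^\sharp[y^a]+O\big(\delta e^{-\eta(t+t'+|x-x'|)}\big),\qquad a=t,x,\tag{3.6}$$
where
$$X^\sharp[g](z,z')=\int X^\sharp(z,z',z'')g(z'')\,dz'',\qquad |X^\sharp|\le C\,1_{t''\le t}\,e^{-\eta(|z-z''|+|z'-z''|)}.\tag{3.7}$$
It is essential that $X^\sharp$ is the same for $a=t$ and $a=x$.

**Lemma 6.** *For small $\gamma$ there are small regular kernels $Z$ (off-diagonal) and $D=\operatorname{diag}(D_j)$ such that*
$$(I+Z)\mathbf A=(\Lambda-\partial_x+D)(I+Z).\tag{3.8}$$

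*Proof.* **The kernel $\bar K$ is small.** Since $\pi F'(0)\iota=\Lambda$,
$$\bar K=\big(\pi F'(0)(I-\iota\pi)+\pi(I-B(0))\partial_x\big)\bar{\mathcal S}.$$
The weighted $H^k$ norms of the kernel of $\gamma J$ are $O(\gamma^{5/4})$. By (2.2), $e^{\eta_0|z|}\bar K$ is $O(\gamma^{5/4})$ in space-time $L^2\cap L^\infty$. Cauchy–Schwarz gives $\|\bar K\|_{\mathcal W}\le C\gamma^{1/4}$, with $C$ independent of $\gamma$.

**The kernel $K$ is regular.** Let $\mathcal L'[\phi]$ and $\mathcal F'[\phi]$ be the derivatives of these operators with respect to $U$ in the direction $\phi$. Their coefficients are linear in $\phi,\phi_x,\phi_{xx}$. Differentiating the equation for $\mathcal S$ gives $\nabla_aK=K'[\partial_aU]$, where
$$K'[\phi]=\pi\mathcal F'[\phi]\mathcal S-\big(\pi\mathcal F-(\Lambda-\partial_x)\pi\big)\mathcal L_\gamma^{-1}\mathcal L'[\phi]\mathcal S.$$
Suppose that $\sum_{i\le4}|\partial_x^i\phi|\le\phi_*$, where $\log\phi_*$ is $\eta_0/4$-Lipschitz. Apply (2.2) with $k=4$, $\alpha=\eta_0$ to $\mathcal S$, and with $k=2$, $\alpha=\eta_0/2$ to $\mathcal L_\gamma^{-1}$. This gives
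$$|K'[\phi](z,z')|\le C\phi_*(z')e^{-\eta_0|z-z'|/2}.$$

Now insert the decomposition (3.2) of $\partial_aU$. The choice $\phi=\mathcal S(\cdot,z'')$, $\phi_*=Ce^{-\eta_0|\cdot-z''|/4}$ defines $K^\sharp$ and proves (3.7). The choice $\phi=r+r_1$, $\phi_*=C\delta e^{-\eta_0t/4}$ bounds the remainder in (3.6). The same argument applied to
$$\mathcal S-\bar{\mathcal S}=-\mathcal L_\gamma^{-1}(\mathcal L-\bar{\mathcal L})\bar{\mathcal S}$$
gives $\|K-\bar K\|_{\mathcal W}\le C_\gamma\delta$.

**The Riccati equation.** Identity (3.8) is equivalent to
$$D=(K+ZK)^{\rm diag},\qquad \big(\nabla_x-(\lambda_i-\lambda_j)\big)Z_{ij}=(DZ-K-ZK)_{ij}\quad(i\ne j).$$
For $\mu\ne0$, the inverse of $\nabla_x-\mu$ on $\mathcal W$ is
$$X\mapsto-\int_0^{(\operatorname{sgn}\mu)\infty}e^{-\mu s}X\big(z+(0,s),z'+(0,s)\big)\,ds.\tag{3.9}$$
Its norm is at most $1/|\mu|$. For small $\|K\|_{\mathcal W}$, a contraction argument gives $Z,D=O(\|K\|_{\mathcal W})$, with Lipschitz dependence on $K$.

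The derivation $\nabla_a$ commutes with (3.9). Differentiating the iteration shows that $\nabla_aZ$ and $\nabla_aD$ are obtained from $\nabla_aK$ by linear maps independent of $a$. These maps are Neumann series built from (3.9), selection of matrix entries, and left and right multiplication by small elements of $\mathcal W$.

Each of these operations is bounded in the weighted supremum norm defined by the bound in (3.7), uniformly in $z''$. The same holds for the weight in the remainder of (3.6). Indeed, multiplication by $X$ has norm at most $\|X\|_{\mathcal W}$, and (3.9) has norm at most $(|\mu|-2\eta)^{-1}$. Thus $Z$ and $D$ are regular. ∎

From now on $\gamma$ is fixed. Put
$$V=(I+Z)y,\qquad \mathcal L_j=\partial_t+\lambda_j\partial_x-\partial_x^2+\partial_xD_j.$$

**Lemma 7.** *For every $j$,*
$$\|\mathcal L_jV_j\|_{L^1(\Omega)}\le C\Big(\|h_0\|_{W^{6,1}}+\delta\|y\|_*+\sum_a\mathcal I(y,y^a)\Big).$$

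*Proof.* By (3.8),
$$(\mathcal L_jV_j)_j=(I+Z)(\partial_t+\partial_x\mathbf A)y+(\nabla_tZ)y+(\nabla_xZ)\mathbf Ay.$$
By (3.2)–(3.5), the first term is $O(\|h_0\|_{W^{6,1}})$ in $L^1(\Omega)$. The same is true of $\mathbf Ay-\mathbf By=(\Lambda-\partial_x)\pi r_1$, where $\mathbf B=\pi\mathcal F\mathcal S\in\mathcal W$. The remainders in (3.6) contribute $O(\delta\|y\|_*)$. What is left is
$$\begin{aligned}Z^\sharp[y^t]y+Z^\sharp[y^x]\mathbf By={}&\big(Z^\sharp[y^t]y-Z^\sharp[y]y^t\big)\\&+\big(Z^\sharp[y^x]\mathbf By-Z^\sharp[y]\mathbf By^x\big)\\&+Z^\sharp[y](y^t+\mathbf By^x).\end{aligned}$$
By (3.7), the first two terms on the right have $L^1$ norms at most $C\mathcal I(y,y^t)$ and $C\mathcal I(y,y^x)$, provided $\kappa\le\eta$.

Equation (1.1) says that $\pi U_t+\pi\mathcal FU_x=0$. By (3.2) and (3.3), $|y^t+\mathbf By^x|\le C\delta e^{-\eta_0t/2}$. So the last term is $O(\delta\|y\|_*)$. ∎

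### 3.3 The constant-coefficient scalar operators

**Lemma 8.** *In the frame moving with speed $\lambda_j$,*
$$\bar{\mathcal L}_j=\partial_t-\partial_x^2(b*\cdot),$$
*where $b$ is the Dirac mass plus a real causal function that is $O(e^{-\eta|z|})$. Its total mass $d$ is positive. The symbol $L(\tau,p)=\tau-p^2\hat b(\tau,p)$, acting on $e^{\tau t+px}$, satisfies*
$$|L(\tau,i\xi)|\ge c(|\tau|+\xi^2)\qquad(\operatorname{Re}\tau\ge0,\ \xi\in\mathbb R).\tag{3.10}$$

*Proof.* Since $\int\bar{\mathcal S}\,dx=\gamma e^{-\gamma t}\iota$, the kernels $\bar K$ and $\bar D$ have zero integral in $x$. Thus $\bar D_j$ has an exponentially decaying primitive in $x$. This gives the stated form.

In the original frame, suppose that the symbol of $\bar{\mathcal L}_j$ vanishes at $(\tau,i\xi)$ with $\operatorname{Re}\tau>-\eta$. The first factor on the right of (3.5) is invertible there, because $\xi^2+\gamma\hat J\ge\gamma>\eta$. By (3.8) and (3.5), there is $v\neq0$ with $v=\pi\hat{\bar{\mathcal S}}v$. Then $\hat{\bar{\mathcal S}}v$ gives a nonzero mode of $\bar{\mathcal L}$, so (2.4) applies.

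In the moving frame there is a branch of zeros $\tau=-d\xi^2+O(\xi^3)$, so $d>0$. Estimate (3.10) now holds near the origin by Taylor expansion. It holds at infinity because $L=\tau+\xi^2+O(|\xi|)$, and in between because $L$ has no zeros. ∎

## 4. A positive renewal kernel

Fix $j$. For a real causal function $q$ with $|q|\le C\delta e^{-\eta|z|}$, put $\mathcal L^q=\bar{\mathcal L}_j+\partial_x(q*\cdot)$. Let $\delta_{\rm D}$ denote the Dirac mass.

**Lemma 9.** *There are $\beta\in(0,\eta)$, causal functions $Y$, $\omega$ and $\Phi_{\mathbf p}$ (for $\mathbf p$ in a ball of $\mathbb R^4$), and a map $q\mapsto\mathbf p(q)$, smooth near $0$ in $L^1(e^{\eta|z|/4}dz)$, with the following properties.*

*(a) On $t\ge0$, $0<\omega\le e^{-\beta|z|}$ and $\log\omega$ is $\eta/8$-Lipschitz.*

*(b) $e^{\beta|z|}Y\in L^1$ and $(|Y|+|Y_x|)*(1_{t>0}e^{-\eta|z|/4})\le C\omega$.*

*(c) $\Phi_{\mathbf p}$ is smooth for $t\ge0$ and vanishes at $t=0$. Its derivatives in $(x,\mathbf p)$ of order at most two are $O(\omega)$.*

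*(d) $\mathcal L^q(Y+\Phi_{\mathbf p(q)})=\delta_{\rm D}-P^q$, where*
$$c\,\omega^{3/2}\le P^q\le C\omega,\qquad |P^q-P^0|\le C\delta\omega.$$

*(e) $\int P^0=1$ and $\int(x-\lambda_jt)P^0=0$.*

What matters in (d) is that the exponent $3/2$ is less than $2$.

*Proof.* Use the coordinates $t/\ell^2$ and $(x-\lambda_jt)/(\ell\sqrt d)$, with $\ell$ large, and multiply the operator by $\ell^2$. Then $\bar{\mathcal L}_j$ becomes $\partial_t-\partial_x^2(b_\ell*\cdot)$. The measures $b_\ell$ have mass one and bounded total variation, and
$$\int|z|e^{A|z|}\,d|b_\ell|\to0\quad(\ell\to\infty)\qquad\text{for every }A.\tag{4.1}$$
The symbols $L_\ell$ converge pointwise to $\tau-p^2$ and satisfy (3.10) uniformly.

**Step 1: a resolvent term.** On the tube $\operatorname{Re}\tau\ge-10$, $|\operatorname{Re}p|\le10$, write $\xi=\operatorname{Im}p$. For fixed $\Gamma>10$, (4.1) gives
$$\Gamma+L_\ell(\tau,p)=L_\ell(\tau+\Gamma,i\xi)+O(1+|\xi|)+o(1)\xi^2,$$
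where the $O$-constant is independent of $\Gamma$. Fix $\Gamma$ large. For large $\ell$, (3.10) then gives $|\Gamma+L_\ell|\ge c(1+|\tau|+|p|^2)$ on the tube.

Let $R$ be the causal function with Laplace transform $(\Gamma+L_\ell)^{-1}$. Put $Y=R+\Gamma R*R$ and $P_\ell=\Gamma^2R*R$. Then $\mathcal L^0Y=\delta_{\rm D}-P_\ell$. Dominated convergence on the contours $\operatorname{Re}\tau=-10$, $\operatorname{Re}p=\pm10$ gives
$$|P_\ell-P_\infty|\le o(1)e^{-10|z|},\qquad P_\infty=\Gamma^2te^{-\Gamma t}(4\pi t)^{-1/2}e^{-x^2/4t}.\tag{4.2}$$

Compare $R$ with the damped heat kernel $R_0$ of symbol $(\Gamma+\tau-p^2/d)^{-1}$. Since $L_\ell=\tau-p^2/d+O_\ell(|p|)$,
$$(1+|p|)|\hat R-\hat R_0|\le C_\ell(1+|\tau|+|p|^2)^{-1}.$$
The right side is square integrable on these contours. Plancherel and Cauchy–Schwarz give $R,R_x,Y,Y_x\in L^1(e^{9|z|}dz)$.

**Step 2: a subsolution of the heat equation.** Let
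$$m(t,s)=e^{3\min(s,0)}(1+t+s_+^2)^{-3}.$$
We construct a smooth $v(t,s)$ on $t\ge0$, with $v(0,\cdot)=0$, such that
$$|v|+|v_s|\le Ce^{3\min(s,0)},\qquad |\partial_t^i\partial_s^kv|\le Cm\quad(2\le2i+k\le4),\tag{4.3}$$
and, for some $0<t_1<t_2$,
$$v_{ss}-v_t\ge cm\quad\text{outside }\{t_1\le t\le t_2,\ s\le2\}.\tag{4.4}$$

Choose a smooth $\theta$ with $\theta''>0$, equal to $e^{3s}$ for $s\le-1$ and to $s^2$ for $s\ge1$. Choose a smooth nondecreasing $\chi$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put
$$v_1=\theta(s)t^{-3}e^{-\theta(s)/4t}-\epsilon_0\,\chi(s/\sqrt t)\,ts^{-6}.$$

For $s\ge1$ we have $v_1=t^{-2}A(\sigma)$, where $\sigma=s/\sqrt t$ and $A=\sigma^2e^{-\sigma^2/4}-\epsilon_0\chi(\sigma)\sigma^{-6}$. Thus
$$(v_1)_{ss}-(v_1)_t=t^{-3}\big(A''+\tfrac\sigma2A'+2A\big).$$
The first part of $A$ contributes $(2+\sigma^2/2)e^{-\sigma^2/4}$ to the bracket. The second contributes $O(\epsilon_0)$ everywhere, and exactly $\epsilon_0(\sigma^{-6}-42\sigma^{-8})$ for $\sigma\ge2$. For small $\epsilon_0$ the bracket is therefore at least $c(1+\sigma^2)^{-3}$. The bounds (4.3) hold in this region by parabolic homogeneity.

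For $s\le1$ and $t\ge1$, all derivatives of $v_1$ are $O(\theta t^{-3})$, and
$$(v_1)_{ss}-(v_1)_t=t^{-3}\big(\theta''+O(\theta/t)\big).$$
This is at least $cm$ for large $t$.

Finally put
$$v=(1-\chi_1)v_1-\chi_1\,te^{3s},\qquad \chi_1=(1-\chi(t))(1-\chi(s)).$$
Then (4.3) holds, $v(0,\cdot)=0$, and $-v_t(0,s)\ge cm(0,s)$. By (4.3), inequality (4.4) also holds for small $t$.

**Step 3: the tails.** In this step $o(1)$ is small when $\ell$ is large and $\delta$ is small depending on $\ell$.

By the implicit function theorem, the symbol of $\mathcal L^q$ has real branches of zeros through points $(\tau_\pm,\mp1)$, with $\tau_\pm=1+o(1)$. Differentiating along these branches gives $c_\pm=\pm2+o(1)$ such that $\mathcal L^q$ annihilates both
$$e^{\tau_\pm t\mp x}\quad\text{and}\quad s_\pm e^{\tau_\pm t\mp x},\qquad s_\pm=\pm(x-c_\pm t).$$
Set $\mathbf p(q)=(\tau_+,\tau_-,c_+,c_-)$, and extend $v$ by zero to $t<0$. We claim that, for $t>0$,
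$$\mathcal L^q\big(e^{\tau_\pm t\mp x}v(t,s_\pm)\big)=e^{\tau_\pm t\mp x}\big(v_t-v_{ss}+o(1)m\big)(t,s_\pm).\tag{4.5}$$

To see this at a given point, subtract from $v$ its first-order Taylor polynomial in $s$ at that point. This does not change the left side. By (4.3), at displacement $\zeta$ the remainder and its $s$-derivative are $O(|\zeta|e^{C|\zeta|}m)$. The increment of $v_{ss}$ obeys the same bound. These bounds hold across $t=0$, since $v(0,\cdot)=0$. Now (4.1) and the smallness of $q$ give (4.5).

Put
$$\Phi_{\mathbf p}=\epsilon_1\sum_\pm e^{\tau_\pm t\mp x}v(t,s_\pm),\qquad m_{\mathbf p}=\sum_\pm e^{\tau_\pm t\mp x}m(t,s_\pm).$$
Let $t_1\le t\le t_2$ and $|x|\to\infty$. The summand for which (4.4) may fail then has weight $O(e^{-2|x|})$. The other has weight at least $ce^{-|x|}|x|^{-6}$. Hence
$$-\mathcal L^q\Phi_{\mathbf p(q)}\ge c\epsilon_1m_{\mathbf p}$$
outside a compact subset $\mathcal C$ of $\{t>0\}$, while $|\mathcal L^q\Phi_{\mathbf p(q)}|\le C\epsilon_1m_{\mathbf p}$ everywhere. Here $\mathcal C,c,C$ do not depend on $\ell,q,\epsilon_1$.

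**Step 4: conclusion.** Let
$$w(z)=t+\min_\pm\max\{\pm x-2t,\,-2(\pm x-2t)\},\qquad \omega=1_{t\ge0}\,e^{-0.9w}.$$
On $t\ge0$, $w$ is $5$-Lipschitz and $|z|/3\le w\le5|z|$. For $\mathbf p$ near $(1,1,2,-2)$, (4.3) gives (c), and
$$ce^{-1.1w}\le m_{\mathbf p}\le C\omega.$$
We have
$$P^q=P_\ell-q*Y_x-\mathcal L^q\Phi_{\mathbf p(q)}.$$
First choose $\epsilon_1$ so small that $P_\infty$ dominates the last term on $\mathcal C$. Then choose $\ell$ large, using (4.2). Finally take $\delta$ small, using $|q*Y_x|\le C_\ell\delta e^{-9|z|}$. We obtain $P^q\ge cm_{\mathbf p}\ge c\omega^{3/2}$. The other bounds in (d) follow from (4.3) and $|\mathbf p(q)-\mathbf p(0)|\le C\delta$.

Returning to the original coordinates gives (a) and (b) for large $\ell$. For (e), evaluate the Laplace transform of (d), with $q=0$, and its gradient at the origin. ∎

Apply the lemma to every $j$, with a common $\beta$, and fix $\kappa=\beta/4$. We write $Y_j$, $\omega_j$, $P_j^q$ when the index is needed.

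We now pass to variable coefficients. Put
$$\Theta(z)=\delta e^{-\eta t/2}+\sum_a\int_{t''<t}e^{-\eta|z-z''|/2}|y^a(z'')|\,dz''.$$
Then $\Theta\le C\delta$, and $\Theta(z_1)\le e^{\eta|z-z_1|/2}\Theta(z)$ whenever $t_1\le t$. By (3.6),
$$|\nabla_aD_j(z,z')|\le C\Theta(z)e^{-\eta|z-z'|/2}.\tag{4.6}$$

For $\zeta$ with time component in $(0,t)$, let $q_z(\zeta)$ be the mollification in $x$, at unit scale, of $(D_j-\bar D_j)(z,z-\zeta)$. Set $q_z(\zeta)=0$ otherwise. Define
$$\mathbf p_z=\mathbf p(q_z),\qquad \mathbf Y_j(z,z')=Y_j(z-z')+\Phi_{\mathbf p_z}(z-z').$$

**Lemma 10.** *We have $\mathcal L_j\mathbf Y_j=I-Q_j$, where $Q_j$ is causal and*
$$|Q_j(z,z')-P_j^{q_z}(z-z')|\le C\Theta(z)\,\omega_j(z-z'),\tag{4.7}$$
$$\Big|\int_\Omega\big(Q_j(z,z')-P_j^0(z-z')\big)dz\Big|\le C\delta e^{-\beta(T-t')}.\tag{4.8}$$

*Proof.* By (4.6), the functions $\partial_tq_z$, $\partial_xq_z$ and $\partial_x^2q_z$ are $O(\Theta(z))$ in $L^1(e^{\eta|\zeta|/4}d\zeta)$. The truncation in time contributes only $O(\delta e^{-\eta t/2})$. So the same derivatives of $\mathbf p_z$ are $O(\Theta(z))$.

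Fix $z,z'$, and evaluate $\mathcal L_j\mathbf Y_j(\cdot,z')$ at $z$. Since $\partial_xD_j=D_j\partial_x+\nabla_xD_j$, estimate (4.6) and Lemma 9(a)–(c) allow us to replace $\mathcal L_j$ by $\mathcal L^{q_z}$. The error is $O(\Theta(z)\omega(z-z'))$.

Next replace $\Phi_{\mathbf p_{z_1}}(z_1-z')$, as a function of $z_1$, by $\Phi_{\mathbf p_z}(z_1-z')$. The differential part of $\mathcal L^{q_z}$ produces an error of the same size. For $t_1\le t$, the $x_1$-derivative of the difference is at most
$$C(1+|z-z_1|)e^{5\eta|z-z_1|/8}\,\Theta(z)\,\omega(z-z').$$
The nonlocal part integrates this against a kernel $O(e^{-\eta|z-z_1|})$, giving the same error again. Lemma 9(d) now yields (4.7).

Finally, $Q_j-P_j^0$ equals $-\partial_t(\Phi_{\mathbf p_z}-\Phi_{\mathbf p(0)})(z-z')$ plus an $x$-derivative. Integration over $\Omega$ gives (4.8). ∎

## 5. Interaction estimates for Markov kernels

**Lemma 11.** *Let $P_1,P_2$ be causal probability densities that are $O(e^{-\beta|z|})$ and bounded below by positive constants on bounded subsets of $\{t>0\}$. Suppose $\int(x-\mu_it)P_i=0$. Given $\kappa>0$, there are $\epsilon_*,C>0$ with the following property.*

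*Let $Q_1,Q_2\ge0$ be causal kernels on a half-plane $t\ge t_0$, with*
$$\int Q_i(z,z')\,dz=1,\qquad |Q_i(z,z')-P_i(z-z')|\le\epsilon_*e^{-\beta|z-z'|}.$$
*Let $R_i=\sum_{k\ge0}Q_i^k$ and $\rho_i=R_i\phi_i$, with $\phi_i\in L^1$. Then $\|\rho_i\|_*\le C\|\phi_i\|_1$, and:*

*(a) if $\mu_1\ne\mu_2$, then $\iint e^{-\kappa|z-z'|}|\rho_1(z)\rho_2(z')|\le C\|\phi_1\|_1\|\phi_2\|_1$;*

*(b) if $P_1=P_2$ and $Q_1=Q_2$, then $\mathcal I(\rho_1,\rho_2)\le C\|\phi_1\|_1\|\phi_2\|_1$.*

*Proof.* We use one observation repeatedly. Let $\mathcal T$ be a positive mass-preserving operator and $\nu_k=\mathcal T^k\nu_0$. If $\varphi$ is bounded and $\mathcal T^*\varphi-\varphi\ge g$, then
$$\sum_{k<m}\int g\,|\nu_k|\le(\operatorname{osc}\varphi)\,\|\nu_0\|_1\qquad\text{for all }m.\tag{5.1}$$
Indeed, normalize $\sup\varphi=0$, use $|\nu_{k+1}|\le\mathcal T|\nu_k|$, and telescope $\int\varphi|\nu_k|$.

Taking $\mathcal T=Q_i$ and $\varphi=\tanh(t-s)$ gives the bound on $\|\rho_i\|_*$.

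**The pair process.** Let the earlier of two particles jump:
$$\mathcal T\nu=(Q_1\otimes I)(1_{t<t'}\nu)+(I\otimes Q_2)(1_{t>t'}\nu).$$
Take $\nu_0=\phi_1\otimes\phi_2$ in (a) and $\nu_0=\phi_1\wedge\phi_2$ in (b). Put $\nu=\sum_k\nu_k$. By (5.1) with $\varphi=\tanh(t+t'-s)$, the series converges in $L^1$ on bounded time ranges. Applying $R_1\otimes R_2$ to $\nu_0=\nu-\mathcal T\nu$ gives
$$(R_1\otimes R_2)\nu_0=(I\otimes R_2)(1_{t<t'}\nu)+(R_1\otimes I)(1_{t>t'}\nu).\tag{5.2}$$
The left side is the function to be estimated.

For small $\kappa'\in(0,\kappa/2)$ and small $\epsilon_*$,
$$\sup_{z'}\int e^{-\frac\kappa2(t''-t')+\kappa'|z''-z'|}Q_i(z'',z')\,dz''<1.$$
The weight is submultiplicative, so the same integral with $R_i$ is bounded. For $t<t'\le t''$ we have
$$\kappa|z-z''|\ge\tfrac\kappa2(t''-t')-\kappa'|z''-z'|+\kappa'|z-z'|.$$
By (5.2), it therefore suffices to prove
$$\sum_k\iint e^{-\kappa'|z-z'|}|\nu_k|\le C\|\nu_0\|_1.\tag{5.3}$$

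**Case (a).** Say $\mu_1>\mu_2$, and put $X=x-x'-\frac12(\mu_1+\mu_2)(t-t')$. Whichever particle jumps, the mean increment of $X$ is at least $c>0$. For $\varphi=\tanh(bX)$, Taylor's formula and the exponential moments give
$$\mathcal T^*\varphi-\varphi\ge(cb-Cb^2)\operatorname{sech}^2(bX).$$
For small $b>0$, (5.1) gives (5.3).

**Case (b).** Put $\zeta=(t-t',\,x-x'-\mu_1(t-t'))$, and let $r$ be its Euclidean norm. Take $\varphi=e^{-br}$, with $b>0$ small.

For the unperturbed kernel, the increment $\Delta$ of $\zeta$ satisfies $\zeta\cdot\mathbb E\Delta\le0$. Indeed, its second component has mean zero, and its first has the sign opposite to $t-t'$. As $r\to\infty$,
$$\mathcal T^*\varphi/\varphi=\mathbb E\,e^{-b\,\zeta\cdot\Delta/r}+O(1/r).$$
By strict Jensen's inequality and compactness of the directions, the expectation is at least $1+3c$ for some $c>0$. So for some $r_0$ and small $\epsilon_*$,
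$$\mathcal T^*\varphi-\varphi\ge c\varphi-C1_{r\le r_0}.$$
By (5.1), it remains to bound $\sum_k\iint_{r\le r_0}|\nu_k|$.

The operator $\mathcal T$ commutes with exchange of the particles, so each $\nu_k$ is antisymmetric. Given a pair $(z,z')$ with $r\le r_0$, choose a unit square $E$ later than both points and at bounded distance from them. For small $\epsilon_*$, the kernel from either point is at least $c$ on $E$. In two steps, both particles can jump into $E$. Thus the images under $\mathcal T^2$ of the point masses at $(z,z')$ and $(z',z)$ both dominate $c^21_{E\times E}$.

For antisymmetric data this common part cancels. Hence
$$\|\nu_{k+2}\|_1\le\|\nu_k\|_1-c^2\iint_{r\le r_0}|\nu_k|.$$
Summing over $k$ finishes the proof. ∎

## 6. Proof of Proposition 4

### 6.1 Renewal densities

For a solution $h$, define $\rho=(\rho_j)\in L^1(\Omega)$ by the Volterra equations
$$(I-Q_j)\rho_j=\mathcal L_jV_j,$$
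with $Q_j$ from Lemma 10. Then $V_j-\mathbf Y_j\rho_j$ has zero initial data and is annihilated by $\mathcal L_j$. It vanishes, by Duhamel's formula for the heat equation and Gronwall's inequality. Therefore
$$y=(I+Z)^{-1}(\mathbf Y_j\rho_j)_j.$$
This linear map is independent of $h$. The $j$th column of its kernel is bounded by $C(|Y_j|+\omega_j)$.

Let $\rho^a$ correspond to $h=\partial_aU$. It follows that
$$\|y\|_*\le C\|\rho\|_*,\qquad \mathcal I(y,y^a)\le C\mathcal I(\rho,\rho^a),\qquad \Theta\le\delta e^{-\eta t/2}+C\sum_{a,k}\omega_k*|\rho_k^a|.\tag{6.1}$$

For an $\mathbb R^n$-valued function $\sigma=\sum_j\sigma_j\mathbf e_j$, put
$$\mathcal J(\sigma)=\sum_{a,j}\mathcal I(\sigma_j\mathbf e_j,\rho^a).$$
This is equivalent to the sum of the same-family terms $\mathcal I(\sigma_j,\rho_j^a)$ and the transversal terms
$$\iint e^{-\kappa|z-z'|}|\sigma_j(z)\rho_k^a(z')|,\qquad k\ne j.$$
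With $Q=\operatorname{diag}(Q_j)$, Lemma 7 gives
$$\|(I-Q)\rho\|_1\le C\big(\|h_0\|_{W^{6,1}}+\delta\|\rho\|_*+\mathcal J(\rho)\big).\tag{6.2}$$

### 6.2 Restoring positivity

By (4.7) and (6.1), we can write
$$Q_j(z,z')=P_j^{q_z}(z-z')+\sum_{a,k}\int b_{jk}^a(z,z',z'')\rho_k^a(z'')\,dz''+O\big(\delta e^{-\eta t/2}\omega_j(z-z')\big),$$
with $|b_{jk}^a|\le C\omega_j(z-z')\omega_k(z-z'')$. To obtain this form, divide the error in (4.7) by its majorant and insert the signs of $\rho_k^a$.

In $Q_j\sigma_j$, we discard the last term and the terms with $k\ne j$. In the term $k=j$, we replace $\rho_j^a(z'')\sigma_j(z')$ by $\rho_j^a(z')\sigma_j(z'')$ wherever $\omega_j(z-z'')>\omega_j(z-z')$. Write $\omega'=\omega_j(z-z')$ and $\omega''=\omega_j(z-z'')$. The resulting operator has the causal kernel
$$\begin{aligned}Q_j^+(z,z')=P_j^{q_z}(z-z')+\sum_a\int\big[&b_{jj}^a(z,z',z'')1_{\omega''\le\omega'}\\&+b_{jj}^a(z,z'',z')1_{\omega''<\omega'}\big]\rho_j^a(z'')\,dz''.\end{aligned}$$

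Since $\int\omega_j(z-z')\omega_k(z-z'')\,dz\le Ce^{-\kappa|z'-z''|}$, the cost of these changes is
$$\|(Q-Q^+)\sigma\|_{L^1(\Omega)}\le C\big(\delta\|\sigma\|_*+\mathcal J(\sigma)\big).\tag{6.3}$$
Where $\omega''\le\omega'$, we have $\omega'\omega''\le(\omega')^{3/2}(\omega'')^{1/2}$. Therefore
$$|Q_j^+(z,z')-P_j^{q_z}(z-z')|\le C\omega_j(z-z')^{3/2}\sum_a\|\rho^a\|_*.\tag{6.4}$$
By Lemma 9(d), $Q_j^+\ge0$ when the $\rho^a$ are small.

### 6.3 Restoring conservation of mass

Put
$$\mathcal M=\sum_a\big(\|\rho^a\|_*+\|(I-Q^+)\rho^a\|_{L^1(\Omega)}\big).$$

**Lemma 12.** *Suppose $\mathcal M\le\delta$. If $\sigma\in L^1(\Omega)$ and $\phi=(I-Q^+)\sigma$ on $\Omega$, then*
$$\|\sigma\|_*\le C\|\phi\|_1,\qquad \mathcal J(\sigma)\le C\delta\|\phi\|_1.\tag{6.5}$$

*Proof.* Extend $Q_j$ and $Q_j^+$ by $P_j^0(z-z')$ for $t>T$. By (6.4) and Lemma 9(d), $Q_j^+\ge0$ and $|Q_j^+-P_j^0|\le C\delta\omega_j$.

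Solve the backward Volterra equation
$$\psi_j=(Q_j^+)^*\psi_j,\qquad \psi_j=1\quad\text{for }t>T.$$
Put $\Psi(s)=\max_j\|\psi_j-1\|_{L^\infty(t>s)}$. Then $\Psi(T)=0$. Since $(Q_j^+)^*1=1+O(\delta)$, Gronwall's inequality gives
$$\Psi(s)\le C(\Psi(s+1)+\delta).\tag{6.6}$$

We claim that there are fixed $\epsilon_2,C_1>0$ such that, if $\Psi(s)\le\epsilon_2$, then (6.5) holds for all $\sigma$ supported in $t\ge s$, and $\Psi(s)\le C_1\delta$. For small $\delta$, this claim and (6.6) prove the lemma by downward induction on $s$.

Suppose then that $\Psi(s)\le\epsilon_2$. On $t\ge s$, the kernels
$$\psi_j(z)\,Q_j^+(z,z')/\psi_j(z')$$
satisfy the hypotheses of Lemma 11, with speeds $\lambda_j$. On $[s,T]\times\mathbb R$, the function $\psi_j\sigma_j$ solves the corresponding renewal equation with source $\psi_j\phi_j$. The function $\psi_j\rho_j^a$ solves it with source
$$1_{s\le t\le T}\,\psi_j\big[(I-Q_j^+)\rho_j^a+Q_j^+(1_{t<s}\rho_j^a)\big],$$
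whose $L^1$ norm is at most $C\mathcal M\le C\delta$.

Multiplying both factors by $\psi_j$ multiplies a wedge product by $\psi_j(z)\psi_j(z')$. Lemma 11 therefore bounds $\|\sigma\|_*$ and the part of $\mathcal J(\sigma)$ involving $1_{t\ge s}\rho^a$. The part involving $1_{t<s}\rho^a$ is at most $C\|\sigma\|_*\|\rho^a\|_*$, because the weight decays exponentially in time. This proves (6.5) for such $\sigma$.

Finally, given any $\phi\in L^1$ supported in $s\le t\le T$, solve for $\sigma$. The equation for $\psi_j$ gives
$$\begin{aligned}\int_\Omega(\psi_j-1)\phi_j&=\int_\Omega\big((Q_j^+)^*1-1\big)\sigma_j\\&=\int_\Omega(Q_j^*1-1)\sigma_j+\int_\Omega(Q_j^+-Q_j)\sigma_j.\end{aligned}$$
By (4.8), (6.3) and (6.5), the right side is bounded in absolute value by $C_1\delta\|\phi\|_1$. Duality gives $\Psi(s)\le C_1\delta$, as claimed. ∎

### 6.4 Conclusion

Suppose $\mathcal M\le\delta$. For any solution $h$, put $\phi=(I-Q^+)\rho$. By (6.2), (6.3) and (6.5),
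$$\|\phi\|_1\le C\|h_0\|_{W^{6,1}}+C\delta\|\phi\|_1.$$
Hence
$$\|\rho\|_*+\|\phi\|_1\le C\|h_0\|_{W^{6,1}}.\tag{6.7}$$
Taking $h=U_t$ and $h=U_x$ gives $\mathcal M\le C\mathcal N_1(U_0)\le C\delta^2\le\delta/2$.

All kernels are causal, so this argument applies to their restrictions to any $[0,T']\subset[0,T]$. The corresponding quantity $\mathcal M(T')$ is continuous and vanishes at $T'=0$. Therefore $\mathcal M\le\delta$ on $[0,T]$, and (6.7) holds. Proposition 4 follows from (6.1) and (3.1)–(3.3). ∎

## 7. Proofs of the main results

**Proof of Theorem 1.** Take $\varepsilon=1$, and first let $U_0\in C_c^\infty$ with $\mathcal N_1(U_0)\le\delta^2$. We use the standard local theory for symmetric hyperbolic–parabolic systems [18, 19] and, under (P), for parabolic systems [1]. It gives a smooth solution that depends smoothly on parameters in the data. The solution continues as long as it stays near $0$ and its $H^7$ norm stays bounded.

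While (2.1) holds, Proposition 4 applied to $U_x$ and $U_t$ gives (1.3). Here $\|U\|_\infty\le\|U_x\|_1$, and $G(U)$ is bounded using (1.1). By (2.3), the first quantity in (2.1) is at most $C\delta^2\le\delta/2$. Also $\|U\|_2$ grows at most linearly. So the solution is global.

Introduce the coordinates
$$X=\big(\pi U,\ \pi^\perp(U-M(\pi U))\big).$$
For small data, $\mathcal N_1$ is equivalent to the norm $\|X\|_\infty+\|X'\|_{W^{7,1}}+\|\pi^\perp X\|_1$. Join two data by a segment in these coordinates, with parameter $\theta$. Proposition 4 applied to $\partial_\theta U$ gives (1.4), after decreasing $\delta_*$.

For general data, cut off $X$ at a large scale and mollify. This increases the norm by at most a fixed factor. The Arzelà–Ascoli theorem gives a global classical solution, and (1.3) and (1.4) pass to the limit.

For uniqueness, the difference $h$ of two solutions satisfying (1.3) with the same data belongs to $L^2$. It solves $\mathcal Lh=O(h)+\Pi\partial_xO(h)$, where $\Pi=I$ under (P). The basic $L^2$ estimate in Lemma 5 and Gronwall's inequality give $h=0$. ∎

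**Proof of Theorem 2.** By (1.3), the family $U^\varepsilon$ is bounded in BV and uniformly Lipschitz in time in $L^1$. Moreover,
$$\|U^\varepsilon-M(\pi U^\varepsilon)\|_1+\|\varepsilon B(U^\varepsilon)U_x^\varepsilon\|_1\le C\varepsilon.$$
Helly's theorem gives a subsequence converging to $M(u)$, where $u$ is a weak solution of (1.2).

Under (E), let $q_H$ be the entropy flux. Then
$$H(U^\varepsilon)_t+q_H(U^\varepsilon)_x\le\varepsilon\big(\nabla H\cdot BU_x^\varepsilon\big)_x,$$
and the right side tends to zero in distributions. Since $\pi^\perp\nabla H(M(u))=0$, the function $H\circ M$ is an entropy for (1.2), with flux $q_H\circ M$ and positive definite Hessian $M'^{\top}H''M'$. Thus $u$ is an entropy solution.

We now use the theorem of Bressan and Guerra [7, Theorem 1.1]. It concerns strictly hyperbolic systems with a strictly convex entropy and genuinely nonlinear or linearly degenerate fields. It states that every $L^1$-continuous entropy solution with values in the domain of the standard semigroup [6] is a semigroup trajectory. That domain contains all $L^1$ functions of sufficiently small total variation. This identifies the limit when $u_0\in L^1$.

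For general $u_0$ we localize. Lemma 5 with $\alpha=-\eta_0$ and Duhamel's formula show that solutions of $\mathcal Lh=0$ satisfy
$$\|e^{-\eta_0\langle x-x_0\rangle}h(t)\|_{H^1}\le Ce^{Ct}\|e^{-\eta_0\langle x-x_0\rangle}h_0\|_{H^1}.$$
Integrate along the homotopy and rescale. If two data agree on $|x-x_0|\le R$, their solutions differ at $(t,x_0)$ by at most $Ce^{(Ct-\eta_0R)/\varepsilon}$. Hence, on any compact set, every limit agrees with the semigroup solution for data cut off sufficiently far away. The limit is therefore unique, and the whole family converges. ∎

**Proof of Corollary 3.** Put $b=\|U_0\|_{W^{6,1}}$. By (1.4) with $\tilde U=0$, we have $\|U(t)\|_1\le Cb$. With $W=\nabla H(U)$ and a small fixed $\theta>0$, let
$$E=\int\big(H(U)-H(0)-\nabla H(0)\cdot U\big)dx+\langle SW_x,W_x\rangle+\theta\big\langle K_0S_0(W-\nabla H(0)),W_x\big\rangle.$$
Then $E\approx\|U\|_{H^1}^2$. The first term dissipates $\|\Pi W_x\|_2^2+\|G(U)\|_2^2$. Up to $O(\delta)\|W_x\|_2^2$, the second dissipates $\|\Pi W_{xx}\|_2^2+\|\pi^\perp W_x\|_2^2$. As in Lemma 5, the third then gives $E'\le-c\|U_x\|_2^2$.

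In particular $E\le Cb^2$. Nash's inequality $\|U\|_2^6\le C\|U\|_1^4\|U_x\|_2^2$ now yields $E^3\le Cb^4\|U_x\|_2^2$. Thus $E'\le-cb^{-4}E^3$, and $E\le Cb^2(1+t)^{-1/2}$. ∎
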